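\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\NF}{\mathrm{NF}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title{The Poisson boundary of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the Poisson boundary of the free Burnside group $B(m,n)$, for $m\ge 2$ and $n$ odd and sufficiently large. For every non-degenerate step distribution with a finite second logarithmic moment, the shortlex normal form of the random walk converges almost surely to an infinite geodesic word, and the walk converges in the horofunction compactification. If the step distribution also has finite entropy, then either limit is the Poisson boundary. This describes in particular all bounded harmonic functions of the simple random walk on $B(m,n)$. The main step is a dichotomy for geodesic quadrilaterals: a geodesic can bypass a stretch of the trajectory only if the increment over that stretch can be recovered, at a small cost in entropy, from the other increments.
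\end{abstract}
\maketitle

\section{Introduction}

The bounded harmonic functions of a random walk on a countable group are encoded by a probability space, its \emph{Poisson boundary}. The \emph{identification problem} asks for a concrete model of this space. The prototype of an answer is due to Dynkin and Malyutov \cite{DM61}: on a free group, the reduced word representing the simple random walk stabilizes letter by letter, and the infinite limit word is the Poisson boundary. The problem has since been solved for large classes of measures on hyperbolic groups \cite{Kai00}, on acylindrically hyperbolic groups \cite{MT18,CFFT22} and on wreath products \cite{Ers11,LP21,FS24}. In each case the group comes with a candidate for the answer, such as a Gromov boundary or a space of lamp configurations. This paper concerns a classical family of groups that comes with no such candidate.

\begin{defn}
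Let $F_m$ be the free group on an alphabet $\mathcal A$ with $m\ge 2$ letters. The \emph{free Burnside group} of rank $m$ and exponent $n$ is $B(m,n)\coloneqq F_m/\langle g^n : g\in F_m\rangle$.
\end{defn}

For large odd $n$ this group is infinite \cite{NA68} and non-amenable \cite{Adi82}; see \cite{CST26} for a recent proof of non-amenability for odd $n\ge 557$. Hence every \emph{non-degenerate} measure on it, meaning one whose support generates the group as a semigroup, has a non-trivial Poisson boundary. The usual methods do not describe this boundary. A torsion group has no loxodromic element in any action on a hyperbolic space, and the asymptotic cones of $B(m,n)$ have no cut points \cite{DS05}. Moreover, the simple random walk spells out each of the infinitely many defining relators infinitely often. Erschler and Kaimanovich \cite{EK23} identify the boundary of certain specially constructed, infinitely supported measures on any group with infinite conjugacy classes. We know of no earlier identification for any non-degenerate finitely supported measure on an infinite free Burnside group.

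\subsection{The Poisson boundary of $B(m,n)$}
Denote by $|\cdot|$ and $d$ the word length and the word metric on $B(m,n)$ with respect to $\mathcal A$. Fix an order on $\mathcal A^{\pm1}$. The \emph{normal form} $\NF(g)$ is the lexicographically first among the shortest words representing $g$. We say that $\mu$ has a \emph{finite second logarithmic moment} if $\sum_g\mu(g)\log^2(1+|g|)<\infty$. Our main result is that the description of Dynkin and Malyutov remains true for free Burnside groups.

\begin{thm}\label{thm: main}
There is $n_0$ such that the following holds for all $m\ge 2$ and all odd $n\ge n_0$. Let $\mu$ be a non-degenerate probability measure on $B(m,n)$ with a finite second logarithmic moment, and let $\{w_t\}_{t\ge0}$ be the $\mu$-random walk.
\begin{enumerate}
\item Almost surely, $w_t$ converges to a point $\varphi$ of the horofunction boundary, and $\NF(w_t)$ converges letter by letter to an infinite geodesic word $\xi$. The limits $\varphi$ and $\xi$ determine each other.
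\item If $\mu$ also has finite entropy, then the horofunction boundary with the law of $\varphi$ is the Poisson boundary of $(B(m,n),\mu)$. Equivalently, so is the space of infinite words with the law of $\xi$.
\end{enumerate}
\end{thm}

On the limit words, the group acts by $g\cdot\xi=\lim_{j}\NF(g\,\xi(j))$, where $\xi(j)$ is the element represented by the first $j$ letters of $\xi$. The theorem covers all non-degenerate measures with a finite first moment, and in particular the finitely supported ones. The measure need not be symmetric, and $n_0$ does not depend on it.

\subsection{Geodesic quadrilaterals and cut vertices}
From now on $G=B(m,n)$, with $m$ and $n$ as in Theorem \ref{thm: main}. In a tree, a geodesic quadrilateral always has two opposite sides that intersect. The following substitute for this fact is the geometric core of the paper.

\begin{thm}\label{thm: hulls}
There are a constant $C_1\ge1$ and subsets $\Hull(x,y)\subseteq G$, for $x,y\in G$, with the following properties.
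\begin{enumerate}
\item We have $\Hull(gx,gy)=g\,\Hull(x,y)$ for all $g\in G$.
\item The set $\Hull(x,y)$ lies in the ball of radius $C_1d(x,y)$ about $x$, and it has at most $\exp\big(C_1\log^2(2+d(x,y))\big)$ elements.
\item For all $x_1,x_2,x_3,x_4\in G$ and every geodesic $q$ from $x_1$ to $x_4$,
\[
q\cap\Hull(x_2,x_3)\neq\varnothing\qquad\text{or}\qquad \Hull(x_1,x_2)\cap\Hull(x_3,x_4)\ne\varnothing .
\]
\end{enumerate}
\end{thm}

We use it to show that the geodesics joining the past of the random walk to its future are forced through single vertices. Let $\{w_t\}_{t\in\Z}$ be the bilateral random walk (see Subsection \ref{subsec: walks}).

\begin{thm}\label{thm: cut}
Let $\mu$ be a non-degenerate probability measure on $G$ with a finite second logarithmic moment. There are $z\in G$ and $k\ge1$ such that, with positive probability, every geodesic from $w_s$ to $w_t$ with $s\le 0$ and $t\ge k$ passes through $z$.
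\end{thm}

The proof of Theorem \ref{thm: hulls} rests on Ol'shanskii's theory of graded diagrams \cite{Ols91}. Lemma \ref{lem: ladder} is a version of Strebel's description of bigons in small cancellation groups \cite{Str90}. Related descriptions for Burnside groups appear in the work of Coulon \cite{Cou18} and Lysenok \cite{Lys23}. Replacing geodesics by small equivariant sets that are forced to intersect is the idea behind Sapir's centroids \cite{Sap15}; see also \cite{AD12}. The closest probabilistic work that we know is \cite{GGO24}, where generic triangles in certain groups of Burnside type are shown to be close to tripods.

We do not treat even or small exponents. The moment condition comes from the size of the hulls, and we do not know whether it can be dropped.

\begin{question}
Is there a non-degenerate measure on $B(m,n)$ with finite entropy for which $\NF(w_t)$ does not converge? If so, what is its Poisson boundary?
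\end{question}

\subsection{Sketch of the proof of Theorem \ref{thm: main}}
Step (4) below uses a recovery argument like the one in Silva's proof of the continuity of asymptotic entropy on wreath products \cite{Sil25}, which builds on \cite{FS24,CFFT22}. There, the increments of the walk over long time intervals are recovered from the final position together with side information of small entropy, and the cost is compared with the entropy that these increments carry. That paper asks whether entropy is continuous on $B(m,n)$, but it does not address the boundary of this group. Our proof has four steps.
\begin{enumerate}
\item Every relator cycle that runs along a geodesic is determined by two of the points where it does so. The hulls are built from such cycles, and this is why they are small.
\item Suppose that a geodesic between a past point and a future point misses the hull of a time interval of length $T$. By Theorem \ref{thm: hulls}, the increment over this interval then belongs to a list of $e^{o(T)}$ elements computed from the other increments. By non-amenability, this is exponentially unlikely.
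\item We insert a long cube-free word at time $0$, much as one inserts Schottky elements in the pivoting method \cite{Gou22}. Applying Step (2) to dyadic time intervals, we trace any geodesic from the past to the future back to the two ends of this word, and it must then pass through the midpoint. This proves Theorem \ref{thm: cut}, and convergence follows.
\item The limit word passes through all the resulting cut vertices. Hence the position of the walk at time $t$ can be recovered from the limit word and side information of entropy $o(t)$. Kaimanovich's criterion concludes the proof.
\end{enumerate}

\subsection{Organization}
Section \ref{sec: prelim} collects the results that we quote. In Section \ref{sec: circles} we study how paths run along relator cycles. We prove Theorem \ref{thm: hulls} in Section \ref{sec: hulls}, Theorem \ref{thm: cut} in Section \ref{sec: cut} and Theorem \ref{thm: main} in Section \ref{sec: main}.

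\section{Preliminaries}\label{sec: prelim}

\subsection{Random walks, entropy and the Poisson boundary}\label{subsec: walks}
Let $\{g_i\}_{i\in\Z}$ be independent elements of $G$ with law $\mu$. The \emph{bilateral random walk} is defined by $w_0=e$ and $w_t=w_{t-1}g_t$ for all $t\in\Z$. We write $H$ for Shannon entropy.

Since $G$ is non-amenable, convolution by a non-degenerate $\mu$ has spectral radius less than $1$ on $\ell^2(G)$ \cite{DG73,BC74}. Thus there are $C_2\ge 1$ and $\rho<1$ such that
\begin{equation}\label{eq: rho}
\mu^{*t}(g)\le C_2\rho^t\qquad\text{for all }g\in G\text{ and }t\ge0.
\end{equation}
In particular, $|w_t|\to\infty$ almost surely.

If $w_t$ converges almost surely in a $G$-equivariant compactification of $G$, then the limit defines a \emph{$\mu$-boundary}, that is, an equivariant quotient of the Poisson boundary. We will use the conditional entropy criterion.

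\begin{thm}[{\cite[Section 4]{Kai00}}]\label{thm: criterion}
Suppose that $H(\mu)<\infty$, and let $\varphi$ be the image of the sample path in a $\mu$-boundary. This $\mu$-boundary is the Poisson boundary if and only if $H(w_t\mid\varphi)=o(t)$.
\end{thm}

We also need the ``obscuring lemma''; see \cite[Lemma 2.4]{CFFT22} and \cite[Section 5.2]{Sil25}.

\begin{lem}\label{lem: obscure}
Let $H(\mu)<\infty$ and $\varepsilon>0$. If $g$ has law $\mu$ and $F$ is any event of sufficiently small probability, then the random variable equal to $g$ on $F$, and to a symbol $\star$ outside $F$, has entropy less than $\varepsilon$.
\end{lem}

\subsection{Horofunctions and normal forms}\label{subsec: horo}
For $y\in G$ put $\varphi_y(x)\coloneqq d(x,y)-|y|$. The \emph{horofunction boundary} consists of the pointwise limits of $\varphi_y$ as $|y|\to\infty$. The action $(g\varphi)(x)=\varphi(g^{-1}x)-\varphi(g^{-1})$ is continuous and satisfies $g\varphi_y=\varphi_{gy}$.

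The normal form of $y$ can be read from $\varphi_y$: after a proper prefix representing $x$, the next letter is the first $a\in\mathcal A^{\pm1}$ with $\varphi_y(xa)=\varphi_y(x)-1$. Consequently, if $|y_j|\to\infty$ and $\varphi_{y_j}\to\varphi$, then $\NF(y_j)$ converges to the infinite geodesic word obtained from $\varphi$ by the same rule.

\subsection{Ol'shanskii's presentation}
We work in the Cayley graph of $G$ with respect to $\mathcal A$. It has no loops or multiple edges, as one sees in the abelianization. A path $p$ has length $|p|$ and endpoints $p_-,p_+$. We write $p[u,v]$ for its subpath between $u$ and $v$, and $[x,y]$ for the geodesic from $x$ to $y$ labelled by $\NF(x^{-1}y)$.

By \cite[\S\S18--19]{Ols91}, the group $G$ has defining relators $A^n$, where $A$ ranges over a set of words called \emph{periods}. The rank of $A$ is its length, and ``in rank $i$'' means modulo the relators of rank at most $i$. A period of rank $i$ is \emph{simple} in rank $i-1$, which implies that it is not conjugate in rank $i-1$ to a power of a shorter word. Distinct periods of rank $i$ are not conjugate in rank $i-1$, even up to inversion.

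The theory involves parameters $\alpha,\beta,\gamma,h^{-1},\epsilon,\zeta,n^{-1}$, each as small as we wish in terms of the previous ones. We take
\[
\alpha\le 10^{-2},\qquad \kappa\coloneqq 3\beta\le 10^{-60}\alpha,
\]
and we take $n$ large in terms of the other parameters and of the numerical constants below. We quote four facts about reduced disc diagrams $\Delta$, which are A-maps by \cite[Lemma 19.4]{Ols91}. All numbers refer to \cite{Ols91}; see also the summaries in \cite[Section 3.1]{OO14} and \cite[Section 4]{GGO24}.

\begin{enumerate}
\item[(O1)] (Corollary 16.1, Lemmas 15.3 and 15.4.) Suppose that $\Delta$ has positive rank and that its contour is divided into at most four sections. Then some cell $\Pi$ has disjoint contiguity subdiagrams to some of these sections, at most one to each, covering more than $(1-\gamma)|\partial\Pi|$ of its boundary. Their side arcs are shorter than $\zeta|\partial\Pi|$. A contiguity arc of length $l$ on $\Pi$ faces an arc of length greater than $l-2\beta|\partial\Pi|$ on the section.
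\item[(O2)] (Corollary 17.1.) Every cell $\Pi$ satisfies $(1-\beta)|\partial\Pi|<|\partial\Delta|$.
\item[(O3)] (Lemma 19.5, Theorem 17.1, \S15.) Let $q$ be a section with an $A^{\pm1}$-periodic label, where $A$ is a period. If no cell of rank $|A|$ is compatible with $q$, then $q$ is smooth of rank $|A|$. Thus the rest of the contour has length at least $(1-\beta)|q|$, and a contiguity subdiagram of degree at least $\epsilon$ meets $q$ in an arc shorter than $(1+\gamma)|A|$. A compatible cell can be removed by a surgery that changes the label of $q$ by $A^{\pm n}$ and lowers the type of $\Delta$ (\S13).
\item[(O4)] (Lemmas 18.6--18.9.) Let $\Delta$ have rank $i$ and contour $p_1q_1p_2q_2$. Suppose that $q_1$ and $q_2$ have $A^{\pm1}$-periodic and $B^{\pm1}$-periodic labels, with $A,B$ simple in rank $i$ and $|A|\ge|B|$. If $|p_1|,|p_2|<\alpha|B|$ and $|q_1|,|q_2|>2h|A|$, then $A$ is conjugate to $B^{\pm1}$ in rank $i$. If moreover $A$ and $B$ are the same word, then $q_1$ and $q_2$ are compatible: $q_1$ and $q_2^{-1}$ have the same period, and some of their phase vertices are joined by a path whose label is trivial in rank $i$.
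\end{enumerate}

A \emph{circle} is a closed path labelled by a defining relator, considered up to starting point and orientation. A circle $L$ has perimeter $|L|\ge n$, so rounding errors of a few edges are negligible compared with $\kappa|L|$. The next proposition is all that we use from the theory of diagrams.

\begin{prop}\label{prop: Olshanskii}
The following hold.
\begin{enumerate}
\item The endpoints of an arc $a$ of a circle $L$ with $|a|\le|L|/2$ are at distance at least $(1-\kappa)|a|$.
\item Let $c_1\cdots c_k$, with $k\le4$, be a closed path whose label is not freely trivial. There are a circle $L$, of perimeter $P$, and a set of indices $i$, called \emph{present}, with non-overlapping arcs $a_i$ of $L$ and subpaths $b_i$ of $c_i$, such that
\[
\textstyle\sum_i|a_i|\ge(1-\kappa)P,\qquad |b_i|\ge|a_i|-\kappa P,\qquad d\big((a_i)_\pm,(b_i)_\pm\big)\le\kappa P .
\]
The arcs $a_i$ are coherently oriented and appear on $L$ in the cyclic order of their indices. We put $|a_i|=0$ for absent indices.
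\item Suppose that one of the paths $c_j$ of a closed path $c_1\cdots c_k$, $k\le 4$, lies in a circle $M$. It can be replaced by a reduced path in $M$ with the same endpoints so that either the label becomes freely trivial, or the conclusion of (2) holds with the extra property that $|a_j|\ge\kappa P$ implies $|b_j|\le2|M|/n$.
\item Let $L$ and $M$ be circles with perimeters in $[P,2P]$. If they have arcs with lengths in $[10hP/n,\,P/10]$ whose corresponding endpoints are at distance less than $\alpha P/n$, then $L=M$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that the endpoints in (1) are joined by a path shorter than $(1-2\beta)|a|$. A reduced diagram between the two paths has perimeter less than $(1-\beta)|L|$. By (O2) its rank is less than that of $L$, and this contradicts (O3).

For (2), apply (O1) to a reduced diagram and map the diagram to the Cayley graph. For (3), choose a diagram of minimal type among those for all admissible replacements of $c_j$. It is reduced and has no cell compatible with the new section, so (O3) applies.

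For (4), join the endpoints by geodesics. By (O2), a reduced diagram for the resulting quadrilateral has rank smaller than the ranks of $L$ and $M$, so both periods are simple in that rank. By (O4) they are conjugate up to inversion in that rank, and hence they are the same word $A$. By (O4) again, $L$ and $M$ both read $A^n$ from a common vertex.
\end{proof}

We say that a path is \emph{taut} if each of its subpaths $r$ satisfies $d(r_-,r_+)\ge0.99|r|$. Taut paths are reduced. Geodesics are taut, and so are arcs covering at most half of a circle.

We record two consequences of Item (2). Going along $L$, we get for present indices $i\neq j$
\begin{equation}\label{eq: gap}
d\big((b_i)_+,(b_j)_-\big)\le3\kappa P+\sum_{l}|a_l|,
\end{equation}
where $l$ runs over the indices strictly between $i$ and $j$ in the cyclic order. Next, the endpoints of $b_i$ are at distance at most $\min\{|a_i|,P-|a_i|\}+2\kappa P$. Therefore
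\begin{equation}\label{eq: half}
\text{if $b_i$ is taut, then }|a_i|\le0.503P\text{ and }|b_i|\le0.51P.
\end{equation}

\section{Taut paths and circles}\label{sec: circles}

Throughout the paper we put $\psi\coloneqq10^{-8}$ and $\tau\coloneqq10^{-15}$.

\begin{defn}
A taut path $p$ \emph{follows} a circle $L$ if it has a subpath of length at least $\psi|L|$ whose endpoints lie within $\tau|L|$ of $L$. A circle $L$ is \emph{attached} to a circle $M$ if $|L|\le5|M|/n$ and $L$ is followed by an arc of $M$ of length at most $|M|/5$. The \emph{shadows} of a circle $M$ and of a taut path $p$ are the sets of vertices defined recursively by
\[
\Sh(M)\coloneqq M\cup\bigcup_{L\text{ attached to }M}\Sh(L),\qquad \Sh(p)\coloneqq p\cup\bigcup_{L\text{ followed by }p}\Sh(L).
\]
\end{defn}

\subsection{The ladder lemma}
The next lemma says that two paths that run side by side can be separated only by circles that both of them follow. Unless stated otherwise, we apply it with $\vartheta=10^{-2}$.

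\begin{lem}\label{lem: ladder}
Let $1000\kappa\le\vartheta\le10^{-2}$ and $\theta=\vartheta/100$. Let $z$ be a vertex of a taut path $p$, and let $Q$ be a taut path or a circle. Suppose that $p$ has vertices $u^-$ before $z$ and $u^+$ after $z$ with $d(u^\pm,Q)\le\theta\,|p[u^\pm,z]|$. Then either $z\in Q$, or there are a circle $L$ of perimeter $P$ and taut subpaths $b$ of $p$ and $b'$ of $Q$ such that:
\begin{enumerate}
\item $b$ and $b'$ have lengths in $[0.46P,0.51P]$, and their endpoints lie within $\kappa P$ of $L$;
\item the endpoints of $b$ lie within $1.1\vartheta P$ of $Q$, and $z$ lies within $110P$ of $b$ along $p$;
\item if $Q$ is a circle, then $L$ is attached to $Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $z\notin Q$. Choose $u^\pm$ as close to $z$ along $p$ as possible, and put $r^\pm=|p[u^\pm,z]|>0$. Then
\begin{equation}\label{eq: minimal}
d(u,Q)>\theta\,|p[u,z]|\quad\text{for every vertex $u$ of $p$ strictly between $u^-$ and $u^+$.}
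\end{equation}
Consider the closed path $c_1c_2c_3c_4$ in which $c_1=p[u^-,u^+]$, $c_2$ is a shortest path from $u^+$ to $Q$, $c_3$ is a reduced path in $Q$, and $c_4$ is a shortest path from $Q$ to $u^-$. If $Q$ is a circle, choose $c_3$ by Proposition \ref{prop: Olshanskii}(3).

If the label were freely trivial, then lifting to the Cayley tree of $F_m$ would show that $z$ lies on $c_2c_3c_4$. This is impossible, since $z\notin Q$ and $d(u^\pm,z)\ge0.99r^\pm>\theta r^\pm$. Thus we obtain $L$, $P$, $a_i$ and $b_i$ as in Proposition \ref{prop: Olshanskii}(2). By \eqref{eq: half}, all $|a_i|$ are at most $0.503P$. Here we use that, if $Q$ is a circle and $|a_3|\ge\kappa P$, then $b_3$ is a short arc of $Q$ and hence is taut.

We claim that $|a_2|,|a_4|<\vartheta P$. By symmetry, it suffices to rule out $|a_2|\ge\vartheta P$. In that case $(\vartheta-\kappa)P\le|c_2|\le\theta r^+$, so $P\le0.011r^+$ and $L$ lies within $0.006r^+$ of $u^+$. Since
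\[
d(u^+,c_4)\ge0.99(r^++r^-)-\theta r^-\ge0.99r^+,
\]
the index $4$ is absent. If the index $1$ is present, then $b_1$ lies within $0.01r^+$ of $u^+$ along $p$. There are two cases.

\textbf{Case 1.} The index $3$ is present. As $c_2$ is a shortest path to $Q$, Inequality \eqref{eq: gap} gives
\[
|a_2|-\kappa P\le|b_2|\le d\big((b_2)_-,Q\big)\le|a_1|+3\kappa P .
\]
Since $|a_1|+|a_2|\ge0.49P$, we get $|a_1|\ge0.24P$. So $u=(b_1)_-$ lies strictly between $z$ and $u^+$, and $d(u,Q)\le3\kappa P\le0.99\,\theta r^+\le\theta|p[u,z]|$. This contradicts \eqref{eq: minimal}.

\textbf{Case 2.} The index $3$ is absent. Then $|a_1|,|a_2|\ge0.49P$, and $u=(b_1)_-$ lies within $3\kappa P$ of $(b_2)_+$. Put $l=d(u^+,(b_2)_+)\ge0.48P$. We have $d(u,Q)\le\theta r^+-l+3\kappa P$, and tautness gives $|p[u,z]|\ge r^+-2l$. This again contradicts \eqref{eq: minimal}.

The claim implies that $|a_1|,|a_3|\ge0.47P$. Put $b=b_1$ and $b'=b_3$, so that (1) holds. By \eqref{eq: gap}, the endpoints of $b$ lie within $(\vartheta+3\kappa)P\le1.1\vartheta P$ of $Q$. If $z\notin b$, then \eqref{eq: minimal} applies to the endpoint $u$ of $b$ nearest to $z$, and gives $|p[u,z]|<110P$. Finally, if $Q$ is a circle, then $0.46P\le|b'|\le2|Q|/n$, which gives (3).
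\end{proof}

\begin{lem}\label{lem: close}
Let $b$ be a taut path whose endpoints lie within $\tau|L|$ of a circle $L$. Let $z$ be a vertex at distance at least $10^{-11}|L|$ along $b$ from both endpoints. Then $d(z,L)\le600|L|/n$, and $b$ contains a vertex of $\Sh(L)$ within $600|L|/n$ of $z$. In particular, a taut path that follows $L$ meets $\Sh(L)$.
\end{lem}
\begin{proof}
We argue by induction on $|L|$. By Lemma \ref{lem: ladder}, either $z\in L$ and we are done, or there is a circle $L'$ attached to $L$ that is followed by a subpath $b_1$ of $b$, with the properties listed in that lemma. Then $b_1$ lies within $111|L'|\le555|L|/n$ of $z$, and also $d(z,L)\le111|L'|$. By induction, applied to the midpoint of $b_1$, this subpath meets $\Sh(L')\subseteq\Sh(L)$.
\end{proof}

A word is \emph{cube-free} if it has no non-empty subword of the form $UUU$. By Thue's theorem \cite{Thu12}, there are arbitrarily long cube-free positive words in two letters.

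\begin{lem}\label{lem: cubefree}
A path labelled by a reduced cube-free word is taut and follows no circle.
\end{lem}
\begin{proof}
Suppose first that such a path $p$ is taut and follows a circle. Choose a circle $L$ of minimal perimeter among those that it follows, and let $A$ be its period. By Lemma \ref{lem: ladder} and minimality, all vertices of some subpath of $p$ of length at least $0.9\psi|L|$ lie on $L$. By Proposition \ref{prop: Olshanskii}(1), consecutive vertices of this subpath are adjacent on $L$. So it is an arc of $L$ of length at least $0.9\psi n|A|\ge3|A|$, and its label contains a cube. This is a contradiction.

Now let $p$ be a shortest non-taut path with a reduced cube-free label, and close it up with a geodesic. This geodesic is shorter than $p$, so the resulting label is not freely trivial. Proposition \ref{prop: Olshanskii}(2) and \eqref{eq: half} give a circle $L$ and a subpath of $p$ of length at least $0.48|L|$ with endpoints within $\kappa|L|$ of $L$. Deleting its last edge yields a taut cube-free path that follows $L$, which we have just excluded.
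\end{proof}

\subsection{Shadows are small}

\begin{lem}\label{lem: unique}
Let $x,y\in G$ satisfy $d(x,y)\ge\psi P/4$. At most one circle with perimeter in $[P,2P]$ passes within $1200P/n$ of both $x$ and $y$.
\end{lem}
\begin{proof}
Let $L$ and $M$ be two such circles. Let $a$ be the shorter arc of $L$ between its vertices nearest to $x$ and $y$. It is taut, it has length at least $\psi P/5$, and its endpoints lie within $2400P/n$ of $M$. Let $z_j$, $j=1,2$, be the vertex at distance $j\lfloor\psi P/15\rfloor$ from $a_-$ along $a$.

Since $n$ is large, Lemma \ref{lem: ladder} applies to $z_j$ with $Q=M$ and $\vartheta=\alpha/20$. The circle that it provides has perimeter at most $10P/n$. Thus there is a vertex $u_j$ within $1110P/n$ of $z_j$ along $a$ such that $d(u_j,M)\le0.55\alpha P/n$. The arc $a[u_1,u_2]$ has length in $[\psi P/20,\psi P/10]$. By Proposition \ref{prop: Olshanskii}(1), the shorter arc of $M$ between the vertices nearest to $u_1$ and $u_2$ has length in $[\psi P/25,\psi P/9]$. Proposition \ref{prop: Olshanskii}(4) now gives $L=M$.
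\end{proof}

\begin{lem}\label{lem: shadow}
There is an absolute constant $C_0$ such that, for every taut path $p$, the set $\Sh(p)$ has at most $C_0(1+|p|)^2$ elements and lies within $C_0|p|$ of $p_-$.
\end{lem}
\begin{proof}
We first show that $p$ follows at most $4|p|/(\psi P)$ circles with perimeter in $[P,2P]$. We may assume that $P\ge n/2$. Mark vertices along $p$ at intervals of $\lfloor\psi P/3\rfloor$. If $p$ follows such a circle $L$, then by Lemma \ref{lem: close} a subpath of length at least $0.9\psi P$ stays within $1200P/n$ of $L$. It contains two consecutive marked vertices, and by Lemma \ref{lem: unique} these determine $L$. This proves the bound.

Every arc of a circle $M$ of length at most $|M|/5$ lies in one of four fixed arcs of length at most $|M|/2$. So at most $8|M|/(\psi P)$ circles with perimeter in $[P,2P]$ are attached to $M$. It follows by induction that $|\Sh(M)|\le|M|^2$. Indeed, summing over the powers of two $P\le5|M|/n$, we get
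\[
|\Sh(M)|\le|M|+\sum_P\frac{8|M|}{\psi P}(2P)^2\le|M|+\frac{320}{\psi n}|M|^2\le|M|^2 .
\]
A circle followed by $p$ has perimeter at most $|p|/\psi$, so the same summation gives $|\Sh(p)|\le1+|p|+32|p|^2/\psi^2$. The bound on distances holds because perimeters decrease geometrically along a chain of attached circles.
\end{proof}

\section{Hulls and the proof of Theorem \ref{thm: hulls}}\label{sec: hulls}

\begin{defn}
Put $c\coloneqq10^{-35}$. A \emph{move} from a pair $(x,y)$ with $x\ne y$ replaces one of its two entries by a vertex of $\Sh([x,y])$, in such a way that the new pair $(x',y')$ satisfies $d(x',y')\le(1-c)\,d(x,y)$. The set $\Hull(x,y)$ is the union of the sets $\Sh([x',y'])$ over all pairs $(x',y')$ that can be reached from $(x,y)$ by zero or more moves.
\end{defn}

Note that a move can only shrink the hull. We will show that, in a geodesic quadrilateral, either two opposite sides have intersecting shadows or one of the corners can be moved.

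\subsection{Geodesic polygons}
In the next lemma indices are taken modulo $k\in\{3,4\}$. We call a set of indices \emph{spanning} if $k=3$ and it contains all three indices, or if $k=4$ and it contains two opposite indices. A non-spanning set with at least two elements has the form $\{i-1,i\}$.

\begin{lem}\label{lem: polygon}
Let $10^{-50}\le\delta\le10^{-25}$ and $\delta'=10^{20}\delta$. Let $p_1,\dots,p_k$ be geodesics of total length $D>0$ with $d((p_i)_+,(p_{i+1})_-)\le\delta D$ for all $i$. Then one of the following holds.
\begin{enumerate}
\item[(a)] Some vertex lies within $2\delta'D$ of $p_i$ for all $i$ in a spanning set.
\item[(b)] Some circle is followed by $p_i$ for all $i$ in a spanning set.
\item[(c)] For some $i$ there is a vertex $o\in p_i$ such that $\Lambda\coloneqq d((p_i)_-,o)\ge\delta'D/5$ and $d(o,p_{i-1})\le10^{-6}\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
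Let $d_i$ be the path metric in which the edges of $p_i$ have weight $0.99$ and all other edges have weight $1$. Every $d_i$-geodesic is taut. For $\mathbf y=(y_1,\dots,y_k)\in G^k$, put
\begin{align*}
E_i(\mathbf y)&\coloneqq d_i((p_i)_-,y_i)+d_i(y_i,y_{i+1})+d_i(y_{i+1},(p_i)_+)-0.99|p_i|\ \ge0,\\
\Phi(\mathbf y)&\coloneqq\sum_iE_i(\mathbf y)+\delta\sum_id_i(y_i,y_{i+1}).
\end{align*}
The function $\Phi$ has finite sublevel sets, so it has a minimizer $\mathbf y$. Comparing with the tuple of initial vertices $(p_i)_-$ gives $\Phi(\mathbf y)\le10\delta D$.

Let $q_i$ be a $d_i$-geodesic from $y_i$ to $y_{i+1}$. It is part of a path from $(p_i)_-$ to $(p_i)_+$ of weight at most $0.99|p_i|+10\delta D$. This path has at least $|p_i|$ edges, so at most $1000\delta D$ of them lie outside $p_i$. Hence
\begin{equation}\label{eq: near}
\text{every vertex of $q_i$ lies within $1000\delta D$ of $p_i$.}
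\end{equation}
If the label of $q_1\cdots q_k$ is freely trivial, then this polygon lifts to a geodesic polygon in a tree. The sides in some spanning set then share a vertex, and (a) holds. Otherwise, let $L$, $P$, $a_i$ and $b_i$ be given by Proposition \ref{prop: Olshanskii}(2).

We claim that the present indices form a spanning set. If not, then by \eqref{eq: half} they are $i-1$ and $i$, and $|a_{i-1}|,|a_i|\ge0.49P$. By \eqref{eq: gap}, the vertex $v=(b_i)_+$ of $q_i$ lies within $3\kappa P$ of $q_{i-1}$. Replace $y_i$ by $v$. Then $E_i$ does not increase, and $E_{i-1}$ increases by at most $6\kappa P$. The term $d_i(y_i,y_{i+1})$ decreases by at least $0.48P$, while $d_{i-1}(y_{i-1},y_i)$ increases by at most $3\kappa P$. So $\Phi$ changes by at most $6\kappa P-0.47\delta P<0$, which is a contradiction.

If $P\le\delta'D$, then the claim and \eqref{eq: near} show that any vertex of $L$ satisfies (a). Suppose that $P>\delta'D$. For each present $i$, there are vertices $o_i^\pm\in p_i$ within $10^{-17}P$ of $(b_i)_\pm$. These lie within $\tau P$ of $L$, and
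\[
d(o_i^-,o_i^+)\ge0.99(|a_i|-\kappa P)-2\cdot10^{-17}P.
\]
Thus $p_i$ follows $L$ whenever $|a_i|\ge2\psi P$.

If (b) fails, then the indices with $|a_i|\ge2\psi P$ are two adjacent ones $i-1$ and $i$, and the other arcs have total length less than $4\psi P$. In this case $d(o_i^-,o_i^+)\ge0.48P$. By \eqref{eq: gap} and \eqref{eq: near}, both $o_i^\pm$ lie within $5\psi P$ of $p_{i-1}$. One of them is at distance at least $0.24P$ from $(p_i)_-$, and it satisfies (c).
\end{proof}

We say that two geodesics are \emph{linked} if they share a vertex or follow a common circle. By Lemma \ref{lem: close}, each of two linked geodesics meets the shadow of the other.

\begin{lem}\label{lem: quadrilateral}
Let $p_1p_2p_3p_4$ be a geodesic quadrilateral of perimeter $D>0$. Then either two opposite sides are linked, or for some $i$ there is a vertex $o\in p_i$ such that $\Lambda\coloneqq d((p_i)_-,o)\ge10^{-31}D$ and $d(o,p_{i-1})\le10^{-6}\Lambda$.
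\end{lem}
\begin{proof}
Apply Lemma \ref{lem: polygon} with $\delta=10^{-50}$. We are done in cases (b) and (c). In case (a), two opposite sides have vertices at distance at most $4\cdot10^{-30}D$. These vertices cut the quadrilateral into two triples of geodesics, one of which has total length $D'\ge D/2$. After relabelling, this triple consists of a terminal segment $p_1'$ of $p_1$, the side $p_2'=p_2$, and an initial segment $p_3'$ of $p_3$.

Apply Lemma \ref{lem: polygon} to this triple with $\delta=10^{-29}$, so that $\delta'=10^{-9}$. In case (b), the sides $p_1$ and $p_3$ are linked. In case (a), the vertex obtained is at distance at least $D'/7$ from some $(p_i')_-$, by the triangle inequality. The nearest vertex of $p_i'$ then satisfies (c).

So we may assume that (c) holds for the triple, with an index $i$, a vertex $o$ and $\Lambda\ge10^{-10}D$. If $i\in\{2,3\}$, this is the second alternative of the lemma. If $i=1$, then both endpoints of the subpath of $p_1$ from $(p_1')_-$ to $o$ lie within $10^{-6}\Lambda$ of $p_3$. If $\Lambda<10^6$, they lie on $p_3$. Otherwise we apply Lemma \ref{lem: ladder} at the midpoint of this subpath. In both cases $p_1$ and $p_3$ are linked.
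\end{proof}

\begin{lem}\label{lem: corner}
Let $p$ and $q$ be geodesics issuing from a vertex $y$. Suppose that $o\in p$ satisfies $\Lambda\coloneqq d(y,o)\ge1$ and $d(o,q)\le10^{-5}\Lambda$. Then there is $v\in p\cap\Sh(q)$ with
\[
d(v,p_+)\le|p|-\Lambda/1000\qquad\text{and}\qquad d(v,q_+)\le|q|-\Lambda/1000 .
\]
\end{lem}
\begin{proof}
If $o\in q$, take $v=o$. Otherwise $\Lambda\ge10^5$, and Lemma \ref{lem: ladder} applies at a midpoint $z$ of $p[y,o]$. If $z\in q$, take $v=z$. If not, let $L$, $P$ and $b$ be as in that lemma, and let $u$ be the endpoint of $b$ farther from $y$. Then
\[
d(y,u)\ge\max\{0.46P,\ \Lambda/2-1-110P\}\ge\Lambda/500 .
\]
By Lemma \ref{lem: close}, the path $b$ contains a vertex $v\in\Sh(L)\subseteq\Sh(q)$ with $d(u,v)\le0.002P$. Hence $d(v,q)\le0.013P$, and
\[
d(v,q_+)\le|q|-d(y,v)+0.026P\le|q|-d(y,u)+0.028P\le|q|-0.9\,d(y,u).
\]
Also $d(v,p_+)=|p|-d(y,v)\le|p|-0.9\,d(y,u)$.
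\end{proof}

\subsection{The proof of Theorem \ref{thm: hulls}}
\begin{proof}[Proof of Theorem \ref{thm: hulls}]
Item (1) holds by construction. For Item (2), put $\Delta=d(x,y)$. A sequence of moves from $(x,y)$ has length $O(\log(2+\Delta))$. By Lemma \ref{lem: shadow}, each move can be made in at most $2C_0(1+\Delta)^2$ ways, and the shadow of each pair reached has at most $C_0(1+\Delta)^2$ elements. This gives the bound on the cardinality. The $j$-th move displaces an entry by at most $2(1-c)^{j-1}\Delta$. Together with Lemma \ref{lem: shadow}, this gives the bound on the radius.

We prove Item (3) by induction on the perimeter $D$ of the quadrilateral with sides $p_i=[x_i,x_{i+1}]$ for $i=1,2,3$, and $p_4=q^{-1}$. The case $D=0$ is trivial. If $p_1$ and $p_3$ are linked, then $\Hull(x_1,x_2)$ meets $\Hull(x_3,x_4)$. If $p_2$ and $p_4$ are linked, then $q$ meets $\Hull(x_2,x_3)$.

Otherwise, Lemma \ref{lem: quadrilateral} provides a corner $x_i$ and a number $\Lambda\ge10^{-31}D$. Lemma \ref{lem: corner} applies to the two sides issuing from $x_i$ in either order, with a parameter at least $\Lambda/2$. If one of these sides is $p_4$, we let it play the role of $p$. We obtain a vertex $v$ in the shadows of both sides, which lies on $q$ if $i\in\{1,4\}$. Replacing $x_i$ by $v$ decreases the distance to each of the two neighbouring corners by at least $\Lambda/2000\ge cD$.

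This replacement is therefore a move for each of the pairs $(x_1,x_2)$, $(x_2,x_3)$, $(x_3,x_4)$ that it affects. If $i\in\{1,4\}$, we also replace $q$ by the corresponding subpath. The three hulls and the geodesic $q$ can only shrink, and the perimeter decreases. The inductive hypothesis concludes the proof.
\end{proof}

\section{Cut vertices and the proof of Theorem \ref{thm: cut}}\label{sec: cut}

\subsection{Recovering an increment that is bypassed}

\begin{lem}\label{lem: crossing}
Let $U,V$ be random finite subsets of $G$, and let $g$ have law $\mu^{*T}$ and be independent of $(U,V)$. Let $N,\Delta\ge1$. Consider the event that $U$ and $V$ have at most $N$ elements each, that they lie in the ball of radius $\Delta$ about $e$, and that some geodesic from a point of $U$ to a point of $gV$ misses $\Hull(e,g)$. This event has probability at most
\[
C_2\,\rho^{T}N^2\exp\big(2C_1\log^2(2+\Delta)\big).
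\]
\end{lem}
\begin{proof}
Suppose that a geodesic from $x\in U$ to $gy\in gV$ misses $\Hull(e,g)$. By Theorem \ref{thm: hulls}, applied to $(x,e,g,gy)$, the set $\Hull(x,e)$ meets $g\,\Hull(e,y)$. Thus
\[
g\in\bigcup_{x\in U,\ y\in V}\Hull(x,e)\,\Hull(e,y)^{-1}.
\]
This set is determined by $(U,V)$. On the event in question it has at most $N^2\exp(2C_1\log^2(2+\Delta))$ elements. Conditioning on $(U,V)$ and using \eqref{eq: rho} gives the result.
\end{proof}

\subsection{Inserting a cube-free word}
We use the same symbol for a word and for the element that it represents.

\begin{prop}\label{prop: marker}
Let $\mu$ be as in Theorem \ref{thm: cut}. There are $\sigma,z\in G$ such that, with probability at least $1/2$, every geodesic from $w_{-s}$ to $\sigma w_t$ with $s,t\ge0$ passes through $z$.
\end{prop}
\begin{proof}
Fix $\varepsilon>0$ such that $\rho'\coloneqq\rho\exp(18C_1\varepsilon^2)<1$. Let $T_0$ be a large integer, and put
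\[
T_j\coloneqq2^jT_0,\qquad\Delta_j\coloneqq(2C_1+1)\,T_{j+2}\exp\big(\varepsilon\sqrt{T_j}\big).
\]
Let $\sigma$ be a positive cube-free word of length $2\lceil10^4\Delta_0\rceil$, and let $z$ be the midpoint of the path from $e$ that it labels. For $t\ge0$ write $x_t=w_{-t}$ and $y_t=\sigma w_t$. For $j\ge0$ define
\begin{align*}
X_j&\coloneqq\Hull(x_{T_{j+1}},x_{T_j})\cup\{x_t:T_j\le t\le T_{j+1}\},\\
Y_j&\coloneqq\Hull(y_{T_j},y_{T_{j+1}})\cup\{y_t:T_j\le t\le T_{j+1}\}.
\end{align*}
We also add the points $x_t$ with $t<T_0$ to $X_0$, and the points $y_t$ with $t<T_0$ to $Y_0$. Write $X_{\le j}=X_0\cup\dots\cup X_j$, and similarly $Y_{\le j}$.

\textbf{Step 1: the increments are not too large.} Let $\mathcal G$ be the event that $|g_i|\le\exp(\varepsilon\sqrt{T_j})$ for all $j\ge0$ and all $|i|\le T_{j+2}$. The variable $W=\varepsilon^{-2}\log^2(1+|g_1|)$ is integrable, so
\[
\P(\mathcal G^c)\le9\sum_{j\ge0}T_j\,\P(W>T_j)\le18\,\E\big[W\mathbf 1_{\{W>T_0\}}\big]\xrightarrow[T_0\to\infty]{}0 .
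\]
On $\mathcal G$, Theorem \ref{thm: hulls}(2) shows that $X_{\le j+1}$ and $\sigma^{-1}Y_{\le j+1}$ lie in the ball of radius $\Delta_j$ about $e$. Hence, if $T_0$ is large, then on $\mathcal G$ and for every $j\ge0$,
\begin{equation}\label{eq: sizes}
\begin{gathered}
2+\mathrm{diam}(X_{\le j+1}\cup Y_{\le j+1})\le\exp\big(2\varepsilon\sqrt{T_j}\big),\\
|X_{\le j+1}|,\ |Y_{\le j+1}|\le\exp(5C_1\varepsilon^2T_j).
\end{gathered}
\end{equation}

\textbf{Step 2: no dyadic interval is bypassed.} Let $\mathcal B_j^+$ be the event that some geodesic from $X_{\le j+1}$ to $Y_{j+1}$ misses $Y_j$. Let $\mathcal B_j^-$ be the event that some geodesic from $X_{j+1}$ to $Y_{\le j+1}$ misses $X_j$. Put
\[
U=y_{T_j}^{-1}X_{\le j+1},\qquad g=y_{T_j}^{-1}y_{T_{j+1}},\qquad V=y_{T_{j+1}}^{-1}Y_{j+1}.
\]
By the equivariance of hulls, these three objects depend only on the increments with indices in $(-\infty,T_j]$, $(T_j,T_{j+1}]$ and $(T_{j+1},\infty)$, respectively. Lemma \ref{lem: crossing} and \eqref{eq: sizes} give
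\[
\P(\mathcal G\cap\mathcal B_j^+)\le C_2\,\rho^{T_j}\exp(10C_1\varepsilon^2T_j+8C_1\varepsilon^2T_j)=C_2(\rho')^{T_j}.
\]
The same bound holds for $\mathcal B_j^-$, using
\[
U=x_{T_{j+1}}^{-1}X_{j+1},\qquad g=x_{T_{j+1}}^{-1}x_{T_j},\qquad V=x_{T_j}^{-1}Y_{\le j+1}.
\]
We can therefore fix $T_0$ so that, with probability at least $1/2$, the event $\mathcal G$ occurs and none of the events $\mathcal B_j^\pm$ does. From now on we work on this event.

\textbf{Step 3: descending to the inserted word.} We show by induction on $j$ that every geodesic $q$ from $X_{\le j}$ to $Y_{\le j}$ passes through $z$. This will prove the proposition.

For $j=0$, the endpoints of $q$ lie within $\Delta_0$ of $e$ and of $\sigma$, respectively, and $10^4\Delta_0$ is at most half the length of the word $\sigma$. By Lemma \ref{lem: cubefree}, the path labelled by $\sigma$ is taut and follows no circle. Lemma \ref{lem: ladder}, applied to this path and to $Q=q$, gives $z\in q$.

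Now let $q$ join $X_{\le j+1}$ to $Y_{\le j+1}$. Since $\mathcal B_j^+$ does not occur, an initial segment of $q$ ends in $Y_{\le j}$. Since $\mathcal B_j^-$ does not occur, a terminal segment of this segment starts in $X_{\le j}$. By the inductive hypothesis, it passes through $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cut}]
Take $\sigma$ and $z$ from Proposition \ref{prop: marker}. By non-degeneracy, there is $k\ge1$ with $\mu^{*k}(\sigma)>0$. The event $\{w_k=\sigma\}$ is independent of the pair of walks $\{w_{-s}\}_{s\ge0}$ and $\{w_k^{-1}w_{k+t}\}_{t\ge0}$, and this pair has the same law as $\{w_{-s}\}_{s\ge0}$ and $\{w_t\}_{t\ge0}$. So the event in the theorem has probability at least $\mu^{*k}(\sigma)/2$.
\end{proof}

\section{The limit word and the proof of Theorem \ref{thm: main}}\label{sec: main}

Fix $z$ and $k$ as in Theorem \ref{thm: cut}. We call $u\in\Z$ a \emph{cut time} if every geodesic from $w_s$ to $w_t$ with $s\le u$ and $t\ge u+k$ passes through $w_uz$. The cut times form a stationary ergodic subset of $\Z$. By Theorem \ref{thm: cut} and the ergodic theorem, they almost surely have positive density in the positive integers.

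\subsection{Convergence}
\begin{proof}[Proof of Theorem \ref{thm: main}(1)]
For $x\in G$, let $\Omega_x$ be the event that there are infinitely many $u\ge0$ with the following property: for all $t\ge u+k$, every geodesic from $e$ or from $x$ to $w_t$ passes through $w_uz$. This event depends only on $\{g_i\}_{i\ge1}$.

By non-degeneracy, there is $s\ge0$ with $\P(w_{-s}=x)>0$. On $\{w_{-s}=x\}$, every cut time $u\ge0$ has the required property, so $\Omega_x$ holds almost surely there. The two events are independent, and hence $\P(\Omega_x)=1$.

Thus almost surely all the events $\Omega_x$ occur. For $u$ as in the definition of $\Omega_x$ and $t\ge u+k$, we have
\begin{equation}\label{eq: stabilize}
\varphi_{w_t}(x)=d(x,w_uz)-|w_uz| .
\end{equation}
So $\varphi_{w_t}$ converges pointwise to a horofunction $\varphi$. By Subsection \ref{subsec: horo}, the words $\NF(w_t)$ converge to an infinite geodesic word $\xi$, which is a function of $\varphi$.

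Conversely, the ray $\xi$ passes through $w_uz$ for every $u$ as above, and $|w_uz|\to\infty$. The sequence $d(x,\xi(j))-j$ is non-increasing, and by \eqref{eq: stabilize} it equals $\varphi(x)$ for infinitely many $j$. Hence $\varphi=\lim_j\varphi_{\xi(j)}$, so $\varphi$ is a function of $\xi$.
\end{proof}

The last equality also gives $g\varphi=\lim_j\varphi_{g\xi(j)}$. So the word associated with $g\varphi$ is $\lim_j\NF(g\,\xi(j))$, which is the action described in the introduction.

\subsection{Recovering the trajectory from the limit word}
\begin{proof}[Proof of Theorem \ref{thm: main}(2)]
By Theorem \ref{thm: criterion} and part (1), it suffices to show that $H(w_t\mid\xi)=o(t)$. Fix $\varepsilon\in(0,1)$, and let $J$ be the set of integers in $[(1-\varepsilon)t,t]$. Let $F_t$ be the event that $J$ contains no cut time. By stationarity, $\P(F_t)\to0$ as $t\to\infty$. Consider the following side information.
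\begin{enumerate}
\item[(i)] The last cut time $u$ in $J$, or the symbol $\star$ on $F_t$.
\item[(ii)] The integer $r=|w_uz|$, which we set equal to $0$ on $F_t$.
\item[(iii)] The increments $g_i$ with $i\in J$.
\item[(iv)] For each $1\le i\le t$, the variable equal to $g_i$ on $F_t$ and to $\star$ outside $F_t$.
\end{enumerate}
Together with $\xi$, these data determine $w_t$. On $F_t$, this follows from (iv). Outside $F_t$, the ray $\xi$ passes through $w_uz$, so that $w_uz=\xi(r)$ and
\[
w_t=\xi(r)\,z^{-1}g_{u+1}\cdots g_t .
\]

It remains to bound the entropy of the side information. The entropy of (i) is at most $\log(t+2)$, and that of (iii) is at most $(\varepsilon t+1)H(\mu)$. By Lemma \ref{lem: obscure}, the entropy of (iv) is at most $\varepsilon t$ for large $t$. For (ii), comparing the law of $r$ with the weights $(1+j)^{-2}$, $j\ge0$, gives $H(r)\le2\,\E\log(1+r)+1$. Moreover,
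\[
\E\log(1+r)\le\log(1+|z|+t)+\E\max_{1\le i\le t}\log(1+|g_i|)=o(t),
\]
because $\log(1+|g_1|)$ is integrable. We conclude that
\[
\limsup_{t\to\infty}\frac{H(w_t\mid\xi)}{t}\le\varepsilon\,(H(\mu)+1).
\]
Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\end{document}
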